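\documentclass[10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T2A,OT1]{fontenc}
\DeclareSymbolFont{cyrillic}{T2A}{cmr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrillic}{216}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bC}{\mathbf C}
\newcommand{\bF}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ob}{\breve{\mathcal O}}
\newcommand{\sO}{\mathscr O}
\newcommand{\sI}{\mathscr I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
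\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\one}{\mathbf 1}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\tp}{top}

\begin{document}

\title[A $p$-converse for self-dual Hecke characters]{A $p$-converse theorem for self-dual Hecke characters over CM fields at ordinary and supersingular primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve with complex multiplication over a totally real field $F$, and let $p$ be an odd prime of good reduction, unramified in $F$ and in the CM field. We prove that if the $p^\infty$-Selmer group of $E/F$ has corank one, then $L(E/F,s)$ has a simple zero at $s=1$ and $E(F)$ has rank one. The prime $p$ may be supersingular. This follows from a theorem on self-dual Hecke characters of arbitrary CM fields, for which we also prove Kolyvagin's conjecture on derived Heegner classes. The proof uses no Iwasawa main conjecture. It rests on a class number formula modulo $p$ for Hecke $L$-values over the field cut out by the residual character.
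\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a CM field with maximal totally real subfield $F$, and let $\Sigma$ be a CM type of $K$. Let $\chi$ be a Hecke character of $K$ of type $\Sigma$, so that $\chi((a))=\prod_{\sigma\in\Sigma}\sigma(a)$ for $a$ congruent to $1$ modulo the conductor. We take $\chi$ to be \emph{self-dual}: $\chi(\fa\cO_K)=\epsilon_{K/F}(\fa)N\fa$ for ideals $\fa$ of $F$. Then $L(\chi,s)$ has centre $s=1$ and a root number $w(\chi)=\pm1$. Fix a prime $p$ and an isomorphism $\bC\simeq\overline\Q_p$. The Bloch--Kato conjecture predicts that
\[
\ord_{s=1}L(\chi,s)=\dim\Sel_{\rm BK}(K,\chi).
\]
We prove this equality whenever either side is at most one, under two conditions on $p$. For a prime $w\mid p$ of $K$, let $\Sigma_w\subset\Hom(K_w,\overline\Q_p)$ consist of the elements of $\Sigma$ that induce $w$. The conditions, in force throughout, are:
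\begin{itemize}
\item[(H1)] $p$ is odd, prime to the conductor of $\chi$, and unramified in $K$ and in the field of values of $\chi$.
\item[(H2)] For each $w\mid p$, the Frobenius of $K_w$ either preserves $\Sigma_w$ ($w$ is \emph{ordinary}) or carries it onto its complement ($w$ is \emph{supersingular}).
\end{itemize}
Condition (H1) excludes finitely many primes. Given (H1), condition (H2) is automatic if $\Sigma$ is induced from an imaginary quadratic field. It also holds for every $\Sigma$ if $p$ splits completely in $F$.

\begin{ithm}[Theorem \ref{thm:main}]\label{thmA}
We have $w(\chi)=(-1)^{\dim\Sel_{\rm BK}(K,\chi)}$, and for $r\in\{0,1\}$,
\[
\dim\Sel_{\rm BK}(K,\chi)=r\quad\Longleftrightarrow\quad\ord_{s=1}L(\chi,s)=r.
\]
When $r=1$, the Selmer group is spanned by a Heegner point.
\end{ithm}

The main assertion is the implication from left to right for $r=1$, which produces a rational point from a Selmer class. For elliptic curves it reads as follows.

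\begin{ithm}[Corollary \ref{cor:ell}]\label{thmB}
Let $E/F$ be an elliptic curve with complex multiplication by an order of $K_0$. Let $p$ be an odd prime, unramified in $FK_0$, above which $E$ has good reduction. If $\Sel_{p^\infty}(E/F)$ has corank $r\in\{0,1\}$, then
\[
\ord_{s=1}L(E/F,s)=\operatorname{rank}E(F)=r,\qquad \#\Sha(E/F)[p^\infty]<\infty.
\]
\end{ithm}

For example, this applies to $y^2=x^3-Dx$, for nonzero $D\in\cO_F$, at every odd $p$ prime to $D$ and to the discriminant of $F$. That includes the supersingular primes $p\equiv3\pmod4$. Theorem \ref{thmA} also has a consequence with no hypothesis on a prime: a self-dual CM abelian variety over $K$, of rank one over its endomorphism field and with finite Tate--Shafarevich group, has analytic rank one (Corollary \ref{cor:sha}).

Behind Theorem \ref{thmA} is a result in arbitrary rank. Let $\chi'$ be a twist of $\chi$ by a quadratic character of $F$ unramified at $p$, with $w(\chi')=-w(\chi)$ and analytic rank at most one. Such twists exist. The pair $(\chi,\chi')$ has a system of Heegner points, and we write $\kappa_\fm$ for the $p$-adic limits of its derived classes (\S\ref{ss:heegner}).

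\begin{ithm}[Theorem \ref{thm:kol}]\label{thmC}
Some $\kappa_\fm$ is nonzero. If $\rho$ is the least number of primes in such an $\fm$, then
\[
\max\{\dim\Sel_{\rm BK}(K,\chi),\ \dim\Sel_{\rm BK}(K,\chi')\}=\rho+1.
\]
\end{ithm}

We outline the proof. Let $L/K$ be the cyclic extension cut out by $\chi$ modulo $p$. In general $L$ is not a CM field. Consider the $L$-values of $\chi\circ N_{L/K}$ twisted by tamely ramified characters of $p$-power order. In Section \ref{sec:constr} we express their leading term modulo $p$ through the Euler class of a CM formal group. In Section \ref{sec:euler} we compute this class: it is a product of Kummer logarithmic derivatives. The leading term is therefore a determinant of $S$-units of $L$, and in Section \ref{sec:nonvan} we make it nonzero by a choice of primes. The $L$-function over $L$ is a product of $L$-functions over $K$, whose trivial zeros already account for its whole order of vanishing. So no factor has an extra zero. In Section \ref{sec:appl} we transfer this to Heegner points by dividing one Gross--Zagier formula by another.

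\begin{rmk*}
We do not treat $p=2$, primes of bad reduction, local CM types outside (H2), or characters of higher weight.
\end{rmk*}

\subsection{Relation to previous works}
Our starting point is the work of Do \cite{Do} on the Bloch--Kato conjecture for certain self-dual characters of biquadratic fields at completely split primes. Its exact Selmer dimensions in positive rank are conditional on the non-vanishing of a diagonal class.

For $F=\Q$ much is known. The converse in rank zero goes back to Rubin \cite{Rub}. In rank one it is due to Burungale--Tian \cite{BT1} and Burungale--Castella--Skinner--Tian \cite{BCST} at ordinary primes; for non-split primes see \cite{BKO,FW}. These proofs use elliptic units. A converse for all elliptic curves over $\Q$ has been announced in \cite{OA}; see also \cite{BT2}.

For general $F$, Hsieh's divisibility \cite{Hs}, completed in \cite{BHTY}, gives the converse in rank zero at ordinary primes under conditions that include $p\nmid6h_K^-$. An extension of the ordinary rank one converse to totally real fields is announced in \cite{BCST}. At supersingular primes, the results of \cite{Buy} rest on the Rubin--Stark conjecture, and we know of no earlier converse for general $F$.

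Several ideas are borrowed. The Eisenstein class is that of Kings--Sprang \cite{KS}. The leading term formula is modelled on Gross's refined class number formula \cite{Gr1}, and its proof on the local cocycles of Dasgupta--Spie\ss\ \cite{DS}; compare also \cite{Col,BKL}. The non-vanishing statement is of the kind studied by Kurihara \cite{Kur}. Limits over varying auxiliary primes appear in \cite{Swe,KN}, and tame deformations are applied to converse theorems in \cite{OA}. Pairing $\chi$ with an auxiliary character follows \cite{BDP,BD}, and the descent in Section \ref{sec:selmer} follows \cite{Kol,How}.

\section{Preliminaries}

\subsection{Hecke characters}
Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, which we enlarge finitely many times. Let $\pi$ be a uniformizer, $\Ob$ the completed maximal unramified extension of $\cO$, and $\bF=\Ob/\pi$. We view Hecke characters as Galois characters through arithmetic Frobenius. A bar denotes reduction modulo $\pi$, $\omega$ is the mod $p$ cyclotomic character, and $c\in G_F$ is a complex conjugation. For self-dual $\xi$, the product $\xi\xi^c$ is the cyclotomic character.

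By (H1), $\chi=\chi_0\langle\chi\rangle$, where $\chi_0$ has finite order prime to $p$ and $\langle\chi\rangle$ takes values in the torsion-free group $1+pW(\bF)$. Let $L$ be the field cut out by $\chi_0$, and put $\Delta=\Gal(L/K)$. The Hecke character $\chi_L=\chi\circ N_{L/K}$ has conductor one, and $\bar\chi_L=1$.

For $w\mid p$ put $q=p$ if $w$ is ordinary and $q=p^2$ otherwise. If $\Sigma_w\ne\emptyset$, then $\bar\chi$ is given on $\cO_{K_w}^\times$ by the norm to $\bF_q^\times$, up to inversion. So $L/K$ has ramification index $q-1$ at $w$. It also follows that $\bar\chi$ and $\bar\chi^c$ differ on inertia at $p$. We call a self-dual character \emph{admissible} if it is $\chi$ or $\chi^c$ times a character of finite order unramified at $p$. Admissible characters satisfy $\bar\xi\neq\bar\xi^c$.

We use three known facts about an admissible $\xi$.
\begin{itemize}
\item[(F1)] Let $\phi$ be a ring class character of odd order whose conductor is a product of $r$ distinct inert primes at which $\xi$ is unramified. Then $w(\xi\phi)=(-1)^rw(\xi)$. See \cite[\S3]{GGP}.
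\item[(F2)] For each $r\in\{0,1\}$, some twist of $\xi$ by a quadratic character of $F$ unramified at $p$ has analytic rank $r$. This is \cite[Thm.~B]{FH}, applied to quadratic characters that are trivial at $p$ and at the bad primes and have a suitable signature.
\item[(F3)] If $L(\xi,1)\ne0$, then the CM abelian variety attached to $\xi$ has finitely many $K$-points \cite[Thm.~B$'$]{Nek2}.
\end{itemize}

\subsection{Limits}
Fix a non-principal ultrafilter on the positive integers; ``almost all $n$'' refers to it. Let $\Ob^*$ be the inverse limit over $k$ of the ultrapowers of $\Ob/p^k$. This is a complete discrete valuation ring of characteristic zero, in which every sequence from $\Ob$ has a limit. Suppose that we are given elements
\[
\theta_n\in\Ob[(\Z/p^n)^b]=\Ob[[T_1,\dots,T_b]]/((1+T_i)^{p^n}-1).
\]
The coefficientwise limit of lifts is a series $\theta\in\Ob^*[[T_1,\dots,T_b]]$, independent of the lifts. At a torsion point $T_i=\zeta_i-1$, $\zeta_i\in\mu_{p^\infty}$, its value is the limit of the values of the $\theta_n$. A nonzero series does not vanish at all torsion points. The \emph{order} of a series is its order of vanishing at $T=0$.

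An \emph{elementary factor} is a function $u(\phi)$ of a character $\phi$ which is a fixed Laurent polynomial in the values of $\phi$ at finitely many fixed primes, with $u(1)\neq0$. In the limit it gives a series of order zero with bounded denominators.

\subsection{Kolyvagin primes}\label{ss:primes}
Each argument below involves finitely many characters, including $\chi$, and finitely many fixed abelian extensions of $K$. Let $P$ be a finite set of primes of $F$ containing those above $p$ and those where these data ramify. Let $K_n$ be the Galois closure over $F$ of the compositum of these extensions and of the fields cut out by the characters modulo $p^n$. It is abelian over $K$ and contains $L(\mu_{p^n})$.

A \emph{Kolyvagin prime} is a sequence $\fl=(\fl_n)$ of primes of $F$ outside $P$ such that $\fl_n$ has Frobenius $c$ in $\Gal(K_n/F)$. Thus $\fl_n$ is inert in $K$ and $N\fl_n\equiv-1\pmod{p^n}$. We often omit the index $n$. Fix a surjection $\log_\fl:K_\fl^\times/F_\fl^\times\to\Z/p^n$. Let $h$ be the class number of $K$. Since $\mu_p\not\subset K$, the formula $a\mapsto\log_\fl(a^h)$ defines a homomorphism $\ell_\fl$ from the ring class group of conductor $\fl$ to $\Z/p^n$. It equals $h\log_\fl$ at $\fl$ and is trivial at the other inert primes.

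For a finite set $\fm$ of Kolyvagin primes and an admissible $\xi$, let $H^1_\fm(\xi)$ be the inverse limit over $k$ of the ultraproducts of the groups $H^1(G_{K,P\cup\fm_n},(\cO/p^k)(\xi))$. For fixed $k$ these groups have bounded order. Hence the long exact sequences and Poitou--Tate duality pass to the limit; compare \cite{Swe}. Since $\bar\xi\neq1$, the module $H^1_\fm(\xi)$ is free of finite rank, and a class not divisible by $\pi$ has nonzero reduction modulo $\pi$ for almost all $n$.

\begin{lem}\label{lem:cheb}
Let $x_i\in H^1_\fm(\xi_i)$, $1\le i\le j$, be nonzero, with $\xi_i$ admissible. There is a Kolyvagin prime $\fl\notin\fm$ with $\loc_\fl x_i\ne0$ for all $i$.

Suppose in addition that for each $n$ we are given two nonzero classes in groups $H^1(K,\bF(\delta))$, where the characters $\delta$ factor through $\Gal(L(\mu_p)/K)$ and satisfy $\delta\ne\delta^c$. Then we can arrange that both classes are nonzero at $\fl_n$.
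\end{lem}

\begin{proof}
We may assume that $\pi\nmid x_i$. Take $n>j$ and work modulo $p^{j+1}$. Each class $x$ in question restricts to a homomorphism on $G_{K_n}$. This is nonzero modulo $\pi$, because $\Gal(K_n/K)$ is abelian and the residual character is nontrivial. Put $x^\natural(g)=x(g)+x(cgc)$. Modulo $\pi$ the two summands transform by different characters of $G_K$, so $x^\natural$ is also nonzero modulo $\pi$.

A group is not a union of two proper subgroups. So we can choose $g\in G_{K_n}$ with $x^\natural(g)\ne0$ for both of the additional classes. Choose $g_i$ with $x_i^\natural(g_i)$ a unit. For $i=1,\dots,j$ in turn, replace $g$ by $gg_i^{p^i}$ if $x_i^\natural(g)\equiv0\pmod{\pi p^i}$. Later steps do not disturb earlier ones, so in the end $x_i^\natural(g)\not\equiv0\pmod{\pi p^i}$ for every $i$. Take $\fl_n$ with Frobenius $gc$ in a sufficiently large finite extension. The prime of $K$ above it has Frobenius $g\cdot cgc$.
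\end{proof}

\section{The construction}\label{sec:constr}

\subsection{An Eisenstein cocycle and its boundary}
Let $M$ be $K$ or $L$, and put $g=[M:\Q]/2$. Let $\Sigma_M$ be the set of embeddings of $M$ above $\Sigma$, and put $N_\Sigma=\prod_{\sigma\in\Sigma_M}\sigma$. Let $\psi$ be a Hecke character of $M$ with $\psi((a))=N_\Sigma(a)$ for $a\equiv1\pmod\ff$. Fix a prime $\fc\nmid p\ff$ modulo which the roots of unity of $M$ are distinct. Let $S$ be a nonempty finite set of primes, prime to $p\ff\fc$, which generates the ray class group modulo $\ff\fc$. The group $\Gamma_S$ of $S$-units congruent to $1$ modulo $\ff\fc$ is free of rank $g-1+|S|$. We write $[\Gamma]$ for the fundamental class of a free abelian group $\Gamma$.

For $\fa$ prime to $p\ff\fc$, let $B_\fa$ be the CM abelian variety $\bC^{\Sigma_M}/\fa\ff\fc$, and put $B=B_{(1)}$. After one enlargement of $\cO$, all the $B_\fa$ are abelian schemes over $\Ob$ with rational $\ff$-torsion. Let $o$ be the origin, $x$ the $\fc$-primary part of the torsion point $-1$, and $y_0$ the $\ff$-primary part of the torsion point $1$. Fix a basis of the invariant $g$-forms on $B$, and transport it to each $B_\fa$ by the natural \'etale isogenies.

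Put $M_S=\prod_{\lambda\in S}M_\lambda$ and $R=\Ob/p^k$. Let $\cS(X)$ denote the locally constant, compactly supported, $R$-valued functions on $X$. We let $\Gamma_S$ act by $(\gamma\Phi)(a)=N_\Sigma(\gamma)\Phi(\gamma^{-1}a)$. Evaluation at zero gives an exact sequence
\begin{equation}\label{eq:ses}
0\to\cS(M_S\smallsetminus0)\to\cS(M_S)\to R(N_\Sigma)\to0.
\end{equation}

The group $\Gamma_S$ acts on the formal group of $B$ over $R$. The complex $\RG_o(B,\sO)$ has cohomology only in degree $g$, and that cohomology contains the class of the point $o$. The composite
\[
R(N_\Sigma)[-g]\to\RG_o(B,\sO)\xrightarrow{o^*}R
\]
is an element $\eu\in\operatorname{Ext}^g_{\Gamma_S}(R(N_\Sigma),R)$. We call it the \emph{Euler class}.

Let $\Phi^S$ be the function on $M$ supported on the elements that are integral outside $S$ and congruent to $1$ modulo $\ff$, where it takes the value $1$ if $a\equiv1\pmod\fc$, the value $-1$ if $a\equiv0\pmod\fc$, and $0$ otherwise.

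\begin{prop}\label{prop:eis}
There is a morphism $\cS(M_S\smallsetminus0)\to R[g-1]$ in the derived category of $R[\Gamma_S]$-modules, compatible with change of $k$, such that the induced map $\Eis:H_{g-1}(\Gamma_S,\cS(M_S\smallsetminus0))\to R$ has the following properties.
\begin{enumerate}
\item If $\partial$ is the connecting map of \eqref{eq:ses}, then $\Eis(\partial y)=\pm\langle\eu,y\rangle$ for $y\in H_g(\Gamma_S,R(N_\Sigma))$.
\item Let $\Phi$ be $\Z$-valued and fixed by a subgroup $\Gamma$ of finite index in $\Gamma_S\cap\cO_M^\times$. Then $\Eis(\Phi\otimes[\Gamma])$ is the reduction of the element
\[
\Omega^{-1}\sum_{a\in\Gamma\backslash M^\times}\frac{\Phi(a)\Phi^S(a)}{N_\Sigma(a)|Na|^s}\Big|_{s=0}
\]
of $\Ob$. Here $\Omega\in\bC^\times$ is independent of $S$, $\Phi$, $\Gamma$ and $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Work over $R$. Let $\mathfrak B$ be the inverse limit of the $B_\fa$, over the ideals $\fa$ supported on $S$ and over multiplication by powers of $p$. The group $\Gamma_S$ acts on $\mathfrak B$, and $o$ and $x$ lift uniquely to fixed $\fc$-torsion sections. Since $[p]^*=p^i$ on $H^i(B_\fa,\sO)$, we have $\RG(\mathfrak B,\sO)=R$. For the ideal sheaves of the sections this gives $\RG(\mathfrak B,\sI_x)=0$ and $\RG(\mathfrak B,\sI_{o\cup x})=R[-1]$.

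Let $Z$ run over the finite unions of sections $a+y_0$ of $B_\fa$, with $a\in M_S/\fa_S$. Let $C$ be the colimit of $\RG_Z(B_\fa,\sO)$ over $Z$ and $\fa$, and let $C'$ be the same colimit with $a=0$ excluded. We use functorial resolutions, so that these are complexes of $\Gamma_S$-modules. All the supports avoid $x$, and those in $C'$ also avoid $o$. Pulling back to $\mathfrak B$ and forgetting supports therefore maps the triangle $C'\to C\to C/C'$ to the triangle
\[
\RG(\mathfrak B,\sI_{o\cup x})\to\RG(\mathfrak B,\sI_x)\xrightarrow{o^*}R.
\]
The complexes $C'$, $C$ and $C/C'$ have cohomology only in degree $g$. The cycle classes $\Phi\mapsto\sum_a\Phi(a)\,{\rm cl}(a+y_0)$ map \eqref{eq:ses}, shifted by $-g$, to their triangle. The twist by $N_\Sigma$ comes from our trivialization of $\Omega^g$. The first component of the composite morphism of triangles is the required morphism. When $\ff=1$ the third component is $\eu$, because the transition maps are \'etale. For general $\ff$ it is the same composite with the class of $y_0$ in place of that of $o$, and $\eu$ in (1) is to be read in this way; we use (1) only for $\ff=1$. This proves (1).

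For (2) we recall the result of Kings and Sprang \cite[\S\S2--3]{KS} in its lowest weight. Let $f$ be a $\Gamma$-invariant function of total sum zero on $D=B_\fa[\fc]$. They construct a class ${\rm EK}(f)\in H^{g-1}(B_\fa\smallsetminus D,\Gamma;\Omega^g)$ with residue $f$. It comes from the unique class with this residue and with coefficients in the completed Poincar\'e bundle. So it is fixed by the trace of $[N]$ for $N\equiv1\pmod\fc$. Its value at a $\Gamma$-fixed torsion point $y\notin D$, capped with $[\Gamma]$, is a fixed nonzero multiple of
\[
\sum_tf(t)\sum_{a\in\Gamma\backslash(y-t+\fa\ff\fc)}N_\Sigma(a)^{-1}|Na|^{-s}\Big|_{s=0}\cdot\bigwedge_\sigma dz_\sigma.
\]

Now pass to the limit over $k$ in the $\Gamma$-equivariant map $\RG(B_\fa,\sI_{o\cup x})\to\RG(\mathfrak B,\sI_{o\cup x})=R[-1]$. By Serre duality we obtain an equivariant morphism $\sI_{o\cup x}\to\Omega^g[g-1]$ over $\Ob$. It restricts to a class in $H^{g-1}(B_\fa\smallsetminus D,\Gamma;\Omega^g)$ with residue $f=\pm(\delta_x-\delta_o)$, whose value at a section $y$ is the image of ${\rm cl}(y)$. If $N>1$ is a power of $p$ with $N\equiv1\pmod\fc$, then $[N]$ lifts to an automorphism of $\mathfrak B$ fixing $o$ and $x$. So our class is fixed by the trace of $[N]$. In characteristic zero its difference with ${\rm EK}(f)$ lies in the subspace $H^{g-1}(B_\fa,\Gamma;\Omega^g)$. There the trace has only the eigenvalues $N^i$ with $i\ge1$, so the difference is zero. After shrinking $\Gamma$, formula (2) follows by linearity.
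\end{proof}

The modules in \eqref{eq:ses} are flat, so the proposition extends to coefficients in any $R$-module.

\subsection{Interpolation of $L$-values}
Let $\phi:G_M\to G$ be a homomorphism to a finite abelian group, unramified outside $S$. Let $\beta=\prod\beta_\lambda$ be the $\Ob[G]$-valued character of the finite ideles attached to $\psi\phi$. Thus $\beta$ takes the value $\psi\phi(\lambda)$ on a uniformizer at an unramified prime $\lambda$, and $\beta=N_\Sigma$ on $M^\times$. For $\lambda\in S$ let $M_\lambda^\times$ act on $\cS(M_\lambda)[G]$ by $(\gamma\Phi)(a)=\beta_\lambda(\gamma)\Phi(\gamma^{-1}a)$. The product of these actions restricts to the given action of $\Gamma_S$. The formula
\[
z_\lambda(\gamma)=\beta_\lambda\cdot(\one_{\gamma\cO_\lambda}-\one_{\cO_\lambda})
\]
defines a $1$-cocycle with values in $\cS(M_\lambda^\times)[G]$. Passing to the limit over $k$, we put
\[
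\theta_S(\psi)=\pm\Eis\Bigl(\bigl(\textstyle\bigcup_{\lambda\in S}z_\lambda\bigr)\cap[\Gamma_S]\Bigr)\in\Ob[G].
\]

\begin{prop}\label{prop:interp}
For a suitable sign, the value of $\theta_S(\psi)$ at any character $\phi$ of $G$ is
\[
\Omega^{-1}\bigl(1-N\fc/\psi\phi(\fc)\bigr)\,L_{S\ff}((\psi\phi)^{-1},0),
\]
where the subscript indicates the omitted Euler factors.
\end{prop}

\begin{proof}
Up to sign, $z_\lambda$ is the image of the generator of $H^1(\Z,\Z[\Z])$ under $\ord_\lambda$ and the equivariant map $i\mapsto\beta_\lambda\one_{\{\ord_\lambda=i\}}$. By Poincar\'e duality the cap product is $\pm\sum_i\Phi_i\otimes[\Gamma_S\cap\cO_M^\times]$. Here $i$ runs over $\Z^S/\Gamma_S$, and $\Phi_i$ is the restriction of $\prod_{\lambda\in S}\beta_\lambda$ to the elements of valuation $i$. By Proposition \ref{prop:eis}(2) we obtain $\Omega^{-1}\sum_{a\in\Gamma_S\backslash M^\times}\Phi^S(a)(\psi\phi)^{-1}(\mathfrak b)$, regularized at $s=0$, where $\mathfrak b$ is the prime-to-$S$ part of $(a)$. An integral ideal $\mathfrak b$ prime to $S\ff$ occurs with total weight $1$ if $\fc\nmid\mathfrak b$, and with total weight $1-N\fc$ otherwise.
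\end{proof}

\subsection{The leading term}
Now take $M=L$, $\psi=\chi_L$ and $\ff=1$. Let $S_0\subset S$ consist of $r$ primes with $\chi_L(\lambda)\equiv1\pmod{p^k}$. Fix $\lambda_0\in S\smallsetminus S_0$, and let $S'$ be the set of the remaining primes of $S$. Put $I=(T_1,\dots,T_b)\subset R[T_1,\dots,T_b]/(T_1,\dots,T_b)^{r+1}$, and let $\phi$ be a character of $G$ with values in $1+I$. For $\lambda\in S_0$ put $\tau_\lambda=\beta_\lambda-1:L_\lambda^\times\to I/I^2$.

\begin{prop}\label{prop:lead}
The value of $\theta_S(\chi_L)$ at $\phi$ is $\varkappa\prod_{\lambda\in S'}(1-\chi_L(\lambda)^{-1})$, where $\varkappa\in I^r$ satisfies
\[
\varkappa\equiv\pm\Bigl\langle\eu\cup\bigcup_{\lambda\in S_0}\tau_\lambda\cup\bigcup_{\lambda\in S'}\ord_\lambda,\ [\Gamma_S]\Bigr\rangle\pmod\pi.
\]
\end{prop}

\begin{proof}
The factor $z_{\lambda_0}$ keeps the cup product supported away from $0\in M_S$. So for $\lambda\ne\lambda_0$ we may change $z_\lambda$ by a coboundary with values in functions on all of $L_\lambda$.

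For $\lambda\in S_0$ we have $\beta_\lambda\equiv1\pmod I$. Hence $z_\lambda-d\one_{\cO_\lambda}$ is $I$-valued, and its value at $0$ is $-\tau_\lambda$ modulo $I^2$. The product of these $r$ cocycles is $I^r$-valued, so we may reduce the other cocycles modulo $I$.

For $\lambda\in S'$ let $z_\lambda^1$ be the cocycle that vanishes on units and sends a uniformizer $\varpi$ to $\one_{\cO_\lambda}$. Modulo $I$, the cocycle $z_\lambda$ vanishes on units and sends $\varpi$ to $\chi_L(\lambda)^{-1}\varpi\cdot\one_{\cO_\lambda}-\one_{\cO_\lambda}$. It is thus cohomologous to $-(1-\chi_L(\lambda)^{-1})z^1_\lambda$. This gives the factorization.

Finally reduce modulo $\pi$. The value of $z_\lambda^1$ at $0$ becomes $\ord_\lambda$, and $z_{\lambda_0}$ becomes $d\one_{\cO_{\lambda_0}}$. So the cycle defining $\varkappa$ is $\pm\partial\bigl((\bigcup\tau_\lambda\cup\bigcup\ord_\lambda)\cap[\Gamma_S]\bigr)$, and Proposition \ref{prop:eis}(1) applies.
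\end{proof}

\section{The Euler class of a CM formal group}\label{sec:euler}

The Euler class is defined whenever a free abelian group $\Gamma$ of finite rank acts on $R[[x_1,\dots,x_g]]$, fixing the origin and acting on the tangent space with determinant one. It is the image in $H^g(\Gamma,R)$ of the invariant class $[1/x_1\cdots x_g]\in H^g(\Gamma,\RG_o)$. It commutes with change of $R$ and is multiplicative in products. We compute it for the formal group of $B$ over $\bF$, with $M=L$, one prime $v\mid p$ at a time.

\subsection{Kummer homomorphisms}
Let $v\mid w\mid p$ be primes of $L$ and $K$ with $\Sigma_w\neq\emptyset$. Let $K'$ be the maximal unramified subfield of $L_v$, with residue field $k'$, and put $e=q-1$. Then $L_v=K'(\varpi)$, where $\varpi^e=pu$ for a root of unity $u\in K'$. By (H2), the embeddings of $K'$ above $\Sigma_w$ form one orbit $\{\sigma_i:i\in\Z/f\}$ under the $q$-Frobenius ${\rm Fr}$, with $\sigma_i={\rm Fr}\circ\sigma_{i-1}$.

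Expansion in powers of $\varpi$ gives a homomorphism $\gamma\mapsto\tilde\gamma$ from $1+\varpi\cO_{L_v}$ onto $1+Zk'[Z]/(Z^{e+1})$. Define homomorphisms $\varphi_j:\cO_{L_v}^\times\to k'$, trivial on the roots of unity of order prime to $p$, by
\[
Z\tilde\gamma'/\tilde\gamma=\sum_{j=1}^e\varphi_j(\gamma)Z^j.
\]
Let $\cL_v\subset\Hom(\cO_{L_v}^\times,\bF)$ be the span of the $\sigma_i\varphi_j$. Put $\cL_v=0$ if $\Sigma_w=\emptyset$, and put $\cL=\bigoplus_v\cL_v$.

\begin{lem}\label{lem:L}
The $\sigma_i\varphi_j$ form a basis of $\cL_v$, and $\cL\simeq\bF[\Delta]^{[F:\Q]}$. On elements $1+pa$ with $a\in\cO_K\otimes\Z_p$, every member of $\cL$ is a linear combination of the $\sigma(a)$ with $\sigma\in\Sigma$. If $w$ is supersingular and $\zeta_p\in L_v$, then $\varphi_{p+1}(\zeta_p)\ne0$.
\end{lem}

\begin{proof}
The $\varphi_j$ with $p\nmid j$ are jointly surjective, and $\varphi_{pj}=\varphi_j^p$. An index $pj$ occurs only if $q=p^2$, and then $p\nmid j$. In that case the $p$-th power of $\sigma_i$ is none of the $\sigma_{i'}$. This proves linear independence. The inertia group of $L_v/K_w$ acts on $\varphi_1,\dots,\varphi_e$ through its $e$ distinct characters, and the unramified quotient permutes the $\sigma_i$ freely. So $\cL_v$ is free of rank $|\Sigma_w|$ over $\bF[\Gal(L_v/K_w)]$. On $1+pa$ only $\varphi_e$ can be nonzero, and it is a multiple of $a$. Finally, $\zeta_p-1$ has valuation $p+1$ when $q=p^2$.
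\end{proof}

\subsection{The computation}

\begin{thm}\label{thm:euler}
Let $\Gamma$ act on the formal group of $B[v^\infty]$ over $\bF$ through a homomorphism to $1+\varpi\cO_{L_v}$. Its Euler class in $H^{ef}(\Gamma,\bF)$ is a nonzero constant times $\bigcup_{i,j}\sigma_i\varphi_j$.
\end{thm}

\begin{proof}
\emph{Step 1: coordinates.} Put $W=W(\bF)$ and $V_i=\cO_{L_v}\otimes_{\cO_{K'},\sigma_i}W$, with basis $1,\varpi,\dots,\varpi^{e-1}$. An element $\gamma\in\cO_{L_v}$ acts on $V_i$ by a matrix $\gamma_i$, and $\gamma_i={\rm Fr}(\gamma_{i-1})$. Let $x_i$ be the vector of coordinates on $V_i$. We write $x^{(q)}$ and $x*y$ for coordinatewise powers and products. With indeterminates $\varepsilon_i$ and ${\rm Fr}(\varepsilon_i)=\varepsilon_i^q$, define
\[
{\rm Log}_i(x)=x_i+\frac{\varepsilon_i}p\,({\rm Fr}_*{\rm Log}_{i-1})(x^{(q)}).
\]
By the functional equation lemma \cite[\S10.2]{Haz}, this is the logarithm of a formal group over $W[\varepsilon]$, and $[\gamma]={\rm Log}^{-1}\circ\gamma\circ{\rm Log}$ is integral. For $\varepsilon_i=1$ we have $([p]x)_i\equiv x_{i-1}^{(q)}\pmod p$, so the height is $[L_v:\Q_p]$. The group is obtained by $\otimes_{\cO_{K'}}\cO_{L_v}$ from a group with complex multiplication by $\cO_{K'}$ of type $\{\sigma_i\}$, and so is $B[v^\infty]$. Since $K'$ is unramified, Dieudonn\'e theory shows that such a group over $\bF$ is determined by its type. So we may compute with these coordinates.

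Grade by $\Z^f$, with $\deg x_i=\mathbf e_i$ and $\deg\varepsilon_i=\mathbf e_i-q\mathbf e_{i-1}$. The action of $\Gamma$ is homogeneous. The class $[1/\prod x]$ has degree $\mathbf d=(-e,\dots,-e)$, and $\prod\varepsilon_i$ is the only monomial in the $\varepsilon_i$ of this degree. The Euler class over $\bF[\varepsilon]$ is therefore $\eu\cdot\prod\varepsilon_i$. We may compute it over $R=\bF[\varepsilon]/(\varepsilon_1^2,\dots,\varepsilon_f^2)$. There the action is polynomial. Solving ${\rm Log}([\gamma]x)=\gamma\,{\rm Log}(x)$ modulo the $\varepsilon_i^2$ gives $([\gamma]x)_i=\gamma_ix_i+\varepsilon_ic_i$, where
\begin{equation}\label{eq:action}
\varepsilon_ic_i=\varepsilon_i\Bigl(b_i(x_{i-1})-\frac qp(\gamma_{i-1}x_{i-1})^{(q-1)}*\varepsilon_{i-1}c_{i-1}\Bigr),\qquad
b_i(x)=\frac{\gamma_ix^{(q)}-(\gamma_{i-1}x)^{(q)}}p.
\end{equation}
The vector $\mathbf v=\varpi^{e-1}$ is fixed by $\Gamma$ modulo $p$. Write $\tp$ for the coefficient of $\mathbf v$. We have $\gamma\mathbf v=\mathbf v+pu(\gamma-1)/\varpi$. So, modulo $p$ and to first order in a vector $y$ with $\tp(y)=0$,
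\begin{equation}\label{eq:b}
b_i(\mathbf v)=\sigma_i\bigl(u(\gamma-1)/\varpi\bigr),\qquad b_i(\mathbf v+y)=b_i(\mathbf v)-\frac qp\tp(\gamma_{i-1}y)\mathbf v.
\end{equation}
From now on $V_i$ denotes its reduction modulo $p$.

\emph{Step 2: restriction to a first-order neighbourhood.} Let $H_i$ be the finite $\Gamma$-stable set of $k'$-rational linear forms $l$ on $V_i$ with $l(\mathbf v)=1$. The complex $\RG_o(R[x])$ is the total complex of the cube $J\mapsto\RG(\{x_i\ne0\text{ for }i\in J\},\sO)$, where $J\subset\Z/f$. Restriction to $\Gamma$-stable affine open sets maps it to the total complex of the cube
\[
J\mapsto\sO_J=R[x][1/l(x_i):i\in J,\ l\in H_i].
\]
Put $X_i=\tp(x_i)$, $y_i=x_i/X_i$ and $r_i=\varepsilon_iX_{i-1}^q/X_i$. The degree zero part of $\sO_{\Z/f}$ is a localization of $\bF[y,r]/(r_1^2,\dots,r_f^2)$. It has the $\Gamma$-equivariant quotient
\[
\cA=\bigotimes_i\cA_i,\qquad\cA_i=\bF[y_i,r_i]/\fn_i^2,\qquad\fn_i=(y_i-\mathbf v,r_i).
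\]
The corresponding quotient in degree $\mathbf d$ is $N=\cA\cdot\prod X_i^{-e}$.

If $i\notin J$, then a term of degree $\mathbf d$ in $\sO_J$ is polynomial in $x_i$, so it must contain $\varepsilon_{i+1}$. Hence the degree $\mathbf d$ part of our cube maps to the cube
\[
\mathcal N:\ J\mapsto\Bigl(\prod_{i\notin J}r_{i+1}\Bigr)N.
\]
For $J=\emptyset$ this is the identity of $\bF\prod\varepsilon_i$. The total complex of $\mathcal N$ is quasi-isomorphic to $N/(r_1,\dots,r_f)[-f]$. So $\eu$ is the image, under the resulting connecting map, of a class
\[
\eta\in H^{(e-1)f}(\Gamma,N/(r_1,\dots,r_f)),
\]
and $\eta$ can be computed modulo all the $\varepsilon_i$, where the action is linear.

For the linear action on $V_i$, the open sets $\{l\neq0\}$, $l\in H_i$, cover $V_i\smallsetminus0$. The class $[1/\prod x]$ is represented up to sign by the invariant \v Cech cocycle
\[
(l_1,\dots,l_e)\mapsto\frac{\det(l_1,\dots,l_e)}{l_1(x_i)\cdots l_e(x_i)}
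\]
of \cite{Scz}. Expand at $y_i=\mathbf v$ and use $e+1=0$ in $\bF$. We find that $\eta=\pm\bigcup\eta_i$, where $\eta_i$ is given by
\begin{equation}\label{eq:eta}
(l_1,\dots,l_e)\mapsto X_i^{-e}\det(l_1,\dots,l_e)\sum_jl_j(y_i),
\end{equation}
evaluated on $\Gamma$-translates of one form in $H_i$.

\emph{Step 3: the cube $\mathcal N$ is a tensor product.} Put $j_i=[\gamma]^*X_i/X_i\in1+\fn_i\cA$. Then $j_i^q=1$, so the $r_i$ are invariant and $\gamma$ multiplies $\prod X_i^{-e}$ by $\prod j_i$. Formulas \eqref{eq:action} and \eqref{eq:b} give, in $\cA$,
\[
([\gamma]x)_i/X_i=\gamma_iy_i+r_ib_i(\mathbf v)-\frac qp\,r_i(j_{i-1}-1)\mathbf v.
\]
Put $a_i=\tp(\gamma_iy_i+r_ib_i(\mathbf v))-1\in\fn_i$. Since $\fn_i^2=0$, we get
\[
[\gamma]^*y_i=\frac{\gamma_iy_i+r_ib_i(\mathbf v)}{1+a_i},\qquad j_i-1=a_i-\frac qp\,r_i(j_{i-1}-1).
\]
In particular $\Gamma$ preserves each $\cA_i$. Let $N_i$ be $\cA_i$ with its action twisted by the cocycle $1+a_i$. If $q=p^2$, then $j_i=1+a_i$ and $N=\bigotimes N_i$.

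If $q=p$, put $t_{i,m}=(-1)^mr_{i+m}\cdots r_{i+1}a_i$ for $0\le m<f$, and put $s_i=\sum_{0\le m<f}(-1)^mr_{i+1}\cdots r_{i+m}$. Then $j_i=\prod_m(1+t_{i-m,m})$ and $1+s_ia_i=\prod_m(1+t_{i,m})$. Therefore $\prod j_i=\prod(1+s_ia_i)$. Consider the algebra automorphism of $\cA$ that multiplies each $\fn_i$ by the invariant unit $s_i$. It commutes with $\Gamma$, preserves the ideals $r_i\cA$, fixes $\prod r_i$, and is the identity modulo $(r_1,\dots,r_f)$. It carries $\prod(1+a_i)$ to $\prod j_i$, so it identifies $\bigotimes N_i$ with $N$.

In both cases $\mathcal N\simeq\bigotimes_i[\bF r_i\to N_i]$. Hence $\eu=\pm\bigcup_i\partial\eta_i$, where $\partial$ is the connecting map of $0\to\bF r_i\to N_i\to N_i/\bF r_i\to0$.

\emph{Step 4: one factor.} The module $N_i$ is the space of linear forms on $V_i\oplus\bF$, where $\gamma(y,r)=(\gamma_iy+rb_i(\mathbf v),r)$. By \eqref{eq:b}, the map $(y,r)\mapsto r+\sigma_i(u)^{-1}Zy(Z)$ identifies this representation with $\bF[Z]/(Z^{e+1})$, on which $\gamma$ acts by $\sigma_i\tilde\gamma$. Lift the forms $l_j$ in \eqref{eq:eta} to translates $\tilde l_j$ of one form on $V_i\oplus\bF$. Given $e+1$ such forms, let $D_j$ be the determinant of the $l$'s with $l_j$ omitted. Then $\sum(-1)^jD_j=0$, because every $l_j$ takes the value $1$ at $\mathbf v$. So the coboundary of the lift is
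\[
-\sum_j(-1)^jD_j\tilde l_j=\pm\det(\tilde l_0,\dots,\tilde l_e)\,r_i.
\]
Any one lift generates $N_i$ freely over $\bF[Z]/(Z^{e+1})$. Thus $\partial\eta_i$ is a nonzero constant times the class of the homogeneous cocycle $(\gamma_0,\dots,\gamma_e)\mapsto\sigma_i\det(\tilde\gamma_0,\dots,\tilde\gamma_e)$.

The group $H_e(\Gamma,\Z)$ is spanned by tori. It remains to check, for power series $\gamma_1,\dots,\gamma_e$ with constant term one taken modulo $Z^{e+1}$, that
\[
\sum_{s\in S_e}{\rm sgn}(s)\det(1,\gamma_{s(1)},\gamma_{s(1)}\gamma_{s(2)},\dots,\gamma_1\cdots\gamma_e)=\det(\varphi_j(\gamma_m))_{j,m}.
\]
This is a polynomial identity over $\Z$, so we may take generic real series. The left side is then $e!$ times the signed Lebesgue volume of the compact quotient of $1+Z\mathbf R[Z]/(Z^{e+1})$ by the group that the $\gamma_m$ generate. The logarithm has unipotent Jacobian, so this volume is the determinant of the coefficients of the $\log\gamma_m$. The coefficient of $Z^j$ in $\log\gamma_m$ is $\varphi_j(\gamma_m)/j$, and the identity follows.
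\end{proof}

\section{Non-vanishing of tame derivatives}\label{sec:nonvan}

\subsection{Two auxiliary primes}
Let $\cH$ be the space of homomorphisms $G_K\to\bF$ that factor through $(\chi,\chi^c)$. It contains the reduction $\psi_1$ of $p^{-1}\log\langle\chi\rangle$, and the analogous homomorphism $\psi_{\rm cyc}$ for the cyclotomic character.

\begin{lem}\label{lem:H}
The homomorphisms $\psi_1$ and $\psi_{\rm cyc}$ are linearly independent. An element of $\cH$ whose restriction to $(\cO_L\otimes\Z_p)^\times$ lies in $\cL$ is a multiple of $\psi_1$. If $\mu_p\subset L$, then the elements of $\cH$ which come by Kummer theory from an element of $\cO_{L,(p)}^\times\otimes\bF$ killed by $\cL$ form a space $\cH'$ of dimension at most one.
\end{lem}

\begin{proof}
Consider $p^{-1}\log$ of the pair formed by $\chi$ and the cyclotomic character. The inertia groups at $p$ generate a sublattice of $\Z_{p^2}\oplus\Z_p$. It is $\Z_p\oplus\Z_p$ if all $w$ are ordinary, the graph of the trace if all $w$ are supersingular, and everything otherwise. This lattice is saturated in $W(\bF)\oplus\Z_p$ and has finite index in the image of $G_K$, so it is the whole image. Hence $\cH$ is spanned by $\psi_1$, $\psi_1^p$ and $\psi_{\rm cyc}$, and its elements are determined by their values on the units $1+pa$. Up to sign, these values are the sums of $\sigma(a)$ over $\Sigma$, over the Frobenius translate of $\Sigma$, and over all embeddings. By (H2), a combination of the three sums that involves only $\sigma\in\Sigma$ is a multiple of the first. With Lemma \ref{lem:L} this proves the first two claims.

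If $\mu_p\subset L$, then $L/K$ is ramified at every $w\mid p$, so every $w$ is supersingular and $\dim\cH=2$. The Kummer class of $\zeta_p$ lies in $\cH$, and it is not killed by $\cL$, by Lemma \ref{lem:L}.
\end{proof}

Recall that $\Delta$ is cyclic of order prime to $p$. So we can choose distinct primes $\lambda_0$ and $\fc$ of $L$, of large residue characteristics, as follows.
\begin{itemize}
\item $\lambda_0$ is inert over $K$, and $\psi_1(\lambda_0)\ne0$.
\item If $\mu_p\subset L$, then $\fc$ is inert over $K$, and no nonzero element of $\cH'$ vanishes at $\fc$.
\item If $\mu_p\not\subset L$, then $N\fc\not\equiv1\pmod p$.
\end{itemize}
Over $K$ we apply Section \ref{sec:constr} with the prime below $\fc$. From now on $S$ is a set of primes of $K$, and $S_L$ is the set of primes of $L$ above it. We require $S$ to contain a fixed finite set $S_2\ni\lambda_0$ that generates the relevant ray class groups of $K$ and $L$. We put $\Gamma=\Gamma_{S_L}$.

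\subsection{Making the regulator nonzero}
The choice of $\fc$ ensures that $\Gamma\otimes\bF$ injects into $L^\times\otimes\bF$ with $\Delta$-stable image. Indeed, $\Gamma$ is the kernel of a surjection from the $S_L$-units onto $(\cO_L/\fc)^\times$, and the $p$-torsion of the latter group is the image of $\mu_p(L)$.

Let $S_0\subset S\smallsetminus S_2$ consist of primes with $N\lambda\equiv1\pmod{p^n}$. For each of them fix a homomorphism $\log_\lambda:K_\lambda^\times\to\Z/p^n$ that is surjective on units; at Kolyvagin primes use the one already chosen. Given $b_\lambda\in\bF$, put $\tau_\lambda=\ord_\lambda+b_\lambda\log_\lambda$ for $\lambda\in S_0$, and $\tau_\lambda=\ord_\lambda$ otherwise. Evaluation of $\cL$, together with the $\tau_\lambda$ composed with local norms, gives a $\Delta$-equivariant map
\[
D:\Gamma\otimes\bF\to\cL^\vee\oplus\bF^{S_L\smallsetminus\lambda_0}.
\]
Its source and target are isomorphic $\bF[\Delta]$-modules, by the unit theorem and Lemma \ref{lem:L}. Its kernel and cokernel do not change if we add primes to $S\smallsetminus S_0$.

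We shall need some freedom in choosing Kolyvagin primes. A \emph{rule} assigns to every finite set $\fm$ of Kolyvagin primes finitely many nonzero classes in groups $H^1_\fm(\xi)$ with $\xi$ admissible. A sequence $\fl_1,\dots,\fl_j$ \emph{obeys} the rule if, for each $i$, the classes assigned to $\{\fl_1,\dots,\fl_{i-1}\}$ are nonzero at $\fl_i$.

\begin{prop}\label{prop:reg}
Fix a rule. There are sets $S_0=S_{0,n}$, of size independent of $n$, and constants $b_\lambda$, such that $D$ is invertible for almost all $n$. Each $\lambda\in S_0$ satisfies $N\lambda\equiv\langle\chi\rangle(\lambda)\equiv1\pmod{p^n}$. The primes of $S_0$ with $\chi_0(\lambda)=1$ form a sequence of Kolyvagin primes that obeys the rule.
\end{prop}

\begin{proof}
For $S_0=\emptyset$ the corank of $D$ is independent of $n$. We show that if the corank is positive, one more prime lowers it. Choose a character $\delta$ of $\Delta$ on whose eigenspace $D$ is singular for almost all $n$. Choose a nonzero element $x$ of the kernel in this eigenspace, and a nonzero functional $y$ on the corresponding cokernel.

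By Kummer theory, $x$ is a nonzero class in $H^1(K,\bF(\omega\delta^{-1}))$. The functional $y$ is a homomorphism on $((\cO_L\otimes\Z_p)^\times\times L_{S_L}^\times)/\Gamma$. By class field theory it is a nonzero class in $H^1(K,\bF(\delta))$. As a character of $G_L$ it is trivial at $\lambda_0$, and it lies in $\cL$ at $p$.

Suppose that $\lambda\notin S$ satisfies the two congruences, that $\delta(\lambda)=1$, and that both $x$ and $y$ are nonzero at $\lambda$. Add $\lambda$ to $S$. On the $\delta$-eigenspace, the term $b_\lambda\log_\lambda$ perturbs $D$ by a map of rank one, which is nonzero on $x$ and whose image is not killed by $y$. So the corank there drops when $b_\lambda\ne0$. For all but finitely many $b_\lambda$, no other corank increases. It remains to find $\lambda$.

If $\delta\ne\delta^c$, Lemma \ref{lem:cheb} gives a Kolyvagin prime which also obeys the rule.

If $\delta=\delta^c$, then $\bar\chi$ does not lie in the group generated by $\delta$ and $\omega$, since $\bar\chi\neq\bar\chi^c$. Let $K_n'$ be the field cut out by $\chi$ and $\chi^c$ modulo $p^n$. There is then an element $g_0\in\Gal(K_n'/K)$ of order prime to $p$ with $\delta(g_0)=\omega(g_0)=1$ and $\bar\chi(g_0)\ne1$.

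We claim that $x$ and $y$ restrict nontrivially to $G_{K_n'}$. If $y$ does not, then $\delta=1$ and $y\in\cH$. By Lemma \ref{lem:H}, $y$ is a multiple of $\psi_1$, which contradicts the choice of $\lambda_0$. If $x$ does not, then $\delta=\omega$, so $\mu_p\subset L$ and $x\in\cH'$. But $x$ is trivial at $\fc$, which contradicts the choice of $\fc$.

The cocycles $x$ and $y$ thus each vanish on a proportion at most $1/p$ of the elements above $g_0$. Since $2/p<1$, Chebotarev's theorem gives the required $\lambda$, with $\chi_0(\lambda)\ne1$.
\end{proof}

\subsection{The factorization}
Let $\fm$ be a finite set of Kolyvagin primes, and let $\xi$ be admissible of type $\Sigma$. Evaluate $\theta_S(\xi)$ at $\prod_{\fl\in\fm}(1+T_\fl)^{\ell_\fl}$, where $S$ is the union of $\fm_n$ and a fixed set, and pass to the limit. This gives a series
\[
\Theta_\fm(\xi)\in\Ob^*[[T_\fl:\fl\in\fm]].
\]
Up to elementary factors it is independent of the fixed data. A torsion point with all $\zeta_\fl^h\neq1$ defines ring class characters $\phi_n$ of conductor $\fm_n$. The value of $\Theta_\fm(\xi)$ there is $\lim u(\phi_n)L(\xi\phi_n,1)$, for an elementary factor $u$. On $T_\fl=0$ the Euler factor at $\fl$ is $1+N\fl_n^{-1}$, which tends to zero. So $\Theta_\fm(\xi)$ is divisible by $\prod T_\fl$.

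\begin{thm}\label{thm:nonvan}
For any rule, there is a subset $\fm$ of a sequence obeying it such that $\Theta_\fm(\chi)$ has order exactly $|\fm|$.
\end{thm}

\begin{proof}
Take $S_0$ from Proposition \ref{prop:reg}, and let $\fn$ be the set of its Kolyvagin primes.

We first realize all local characters at $S_0$ globally. The subgroup of $K^\times/K^{\times p}$ with valuations divisible by $p$ outside $S_0$ has bounded order. Choose a set $S_1$ of boundedly many new primes, with $N\lambda\equiv1\pmod{p^n}$ and $\psi_1(\lambda)\neq0$, such that this subgroup injects into $\prod_{S_1}K_\lambda^\times/K_\lambda^{\times p}$. This is possible because $\psi_1$ and every nontrivial Kummer class stay nontrivial over $K(\mu_{p^n})$. By Poitou--Tate duality, every family of homomorphisms $K_\lambda^\times\to\Z/p^n$, $\lambda\in S_0$, comes from a homomorphism on $G_K$ unramified outside $S_0\cup S_1$. Choose such homomorphisms $\ell'_\lambda$ and $\ell''_\lambda$, equal to $\ord_\lambda$ and $\log_\lambda$ at $\lambda$ and zero at the rest of $S_0$. Put
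\[
\phi=\prod_{\lambda\in S_0}(1+s_\lambda)^{\ell'_\lambda}(1+t_\lambda)^{\ell''_\lambda},\qquad S=S_0\cup S_1\cup S_2.
\]
Let $\theta_L$ be the limit of $\theta_{S_L}(\chi_L)$ at $\phi|_{G_L}$. For a character $\eta$ of $\Delta$, let $\theta_\eta$ be the limit of $\theta_S(\chi\eta)$ at $\phi$.

We claim that $\theta_L$ has order exactly $|S_{0,L}|$. Apply Proposition \ref{prop:lead} with $k$ fixed and $n$ large. A subgroup of $\Gamma$ of index prime to $p$ consists of principal units at $p$. So Theorem \ref{thm:euler} shows that $\eu$ is, modulo $\pi$, the cup product of a basis of $\cL$. The reduction of $\varkappa$, evaluated at $s_\lambda=1$ and $t_\lambda=b_\lambda$, is then a nonzero multiple of $\det D$. Hence $\varkappa$ has a unit coefficient. The Euler factors at $S_2$ are fixed nonzero numbers, and those at $S_1$ have $p$-adic valuation one. So the product of the Euler factors has valuation bounded independently of $n$ and $k$. Letting $k$ grow proves the claim.

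By Proposition \ref{prop:interp} and the factorization of $L$-functions,
\begin{equation}\label{eq:artin}
\theta_L=\prod_\eta\theta_\eta\quad\text{up to elementary factors.}
\end{equation}
Let $S_\eta$ be the set of $\lambda\in S_0$ with $\chi_0\eta(\lambda)=1$. On the locus $s_\lambda=t_\lambda=0$, the character $\phi$ is trivial at $\lambda$. There $\theta_S(\chi\eta)$ is a multiple of $1-\chi\eta(\lambda)^{-1}$, which tends to zero if $\lambda\in S_\eta$. Therefore
\[
\theta_\eta\in\bigcap_{\lambda\in S_\eta}(s_\lambda,t_\lambda)=\prod_{\lambda\in S_\eta}(s_\lambda,t_\lambda).
\]
The number of $\eta$ with $\lambda\in S_\eta$ is the number of primes of $L$ above $\lambda$. So $\sum_\eta|S_\eta|=|S_{0,L}|$, and \eqref{eq:artin} forces every $\theta_\eta$ to have order exactly $|S_\eta|$.

For $\eta=1$ we have $S_\eta=\fn$. So for some $\fm\subset\fn$, the monomial $\prod_{\fl\in\fm}t_\fl\prod_{\fl\in\fn\smallsetminus\fm}s_\fl$ occurs in $\theta_1$. Now multiply $\phi$ by $\prod_{\fl\in\fn}(1+T_\fl)^{\ell_\fl}$. By the same argument, the new series lies in the product of the ideals $(s_\fl,(1+t_\fl)(1+T_\fl)^h-1)$ for $\fl\in\fn$. Its leading form is thus obtained from that of $\theta_1$ by replacing $t_\fl$ with $t_\fl+hT_\fl$.

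Set all the variables to zero except the $T_\fl$ for $\fl\in\fm$ and the $s_\fl$ for $\fl\in\fn\smallsetminus\fm$. The result still has order $|\fn|$. It is divisible by the Euler factors $1-(1+s_\fl)^{-1}$ for $\fl\in\fn\smallsetminus\fm$, and in the quotient $\prod_{\fl\in\fm}T_\fl$ has a nonzero coefficient. Setting the $s_\fl$ to zero in the quotient gives a multiple of $\Theta_\fm(\chi)$. Hence $\Theta_\fm(\chi)$ has order $|\fm|$.
\end{proof}

\section{Selmer groups}\label{sec:selmer}

\subsection{Transverse conditions}
Let $\xi$ be admissible and $\fl$ a Kolyvagin prime. The limit of the local cohomology groups at $\fl$ is free of rank two, with basis $\ord_\fl,\log_\fl$. We call the line spanned by $\log_\fl$ \emph{transverse}. Let $\Sel_\fm(\xi)\subset H^1_\fm(\xi)[1/p]$ be defined by the Bloch--Kato conditions at $P$ and the transverse conditions at $\fm$. Thus $\Sel_\emptyset(\xi)=\Sel_{\rm BK}(K,\xi)$.

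\begin{lem}\label{lem:pm}
Let $\fl\notin\fm$. Exactly one of $\Sel_\fm(\xi)$ and $\Sel_{\fm\cup\fl}(\xi)$ has nonzero localization at $\fl$. The other is the kernel of that localization, and has codimension one in it.
\end{lem}

\begin{proof}
The representation ${\rm Ind}_K^F\xi$ has cyclotomic determinant. By Shapiro's lemma, the local cohomology groups therefore carry nondegenerate symmetric pairings. The Bloch--Kato, unramified and transverse conditions are Lagrangian. By Poitou--Tate duality, the Selmer group with no condition at $\fl$ has Lagrangian image in the local plane at $\fl$. The only isotropic lines of that plane are the unramified one and the transverse one.
\end{proof}

\subsection{Heegner points}\label{ss:heegner}
Let $\xi_1,\xi_2$ be admissible characters of type $\Sigma$ with opposite root numbers. The character $\xi_1/\xi_2$ is trivial on the ideles of $F$. So it equals $\nu/\nu^c$ for a character $\nu$ of finite order, which we may take unramified at $p$. Let $A/F$ be the abelian variety of the theta series of $\xi_1\nu^{-1}$, and let $V$ be its two-dimensional $p$-adic representation. Over $K$ we have
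\[
V\otimes\nu=\xi_1\oplus\xi_2^c.
\]
The corresponding $L$-function is $L(\xi_1,s)L(\xi_2,s)$, of sign $-1$. Hence $A$ is parametrized by the Shimura curves of the incoherent quaternion algebra singled out by the Tunnell--Saito theorem. A parametrization $f$ gives a Heegner point $y\in\Sel_{\rm BK}(K,V\otimes\nu)$. A parametrization $f^\vee$ of $A^\vee$ gives a point $y^\vee$ for $\nu^{-1}$. The formula of Yuan--Zhang--Zhang \cite[Thm.~1.2]{YZZ} (see also \cite[\S1.1]{Dis}) states that
\begin{equation}\label{eq:GZ}
\langle y,y^\vee\rangle_{\rm NT}=C\cdot\bigl(L(\xi_1,s)L(\xi_2,s)\bigr)'_{s=1}\cdot\prod_vQ_v(f_v,f_v^\vee,\nu_v).
\end{equation}
Here the points are normalized as averages, $C\neq0$ is independent of $\nu$, and the $Q_v$ are normalized local toric integrals. We fix $f$ and $f^\vee$, spherical at $p$, with $\prod Q_v\ne0$. Then $y$ and $y^\vee$ are nonzero exactly when the derivative is nonzero. We enlarge $P$ so that all data are unramified outside it.

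We recall Kolyvagin's construction; see \cite{Gr2,McC,Nek1}. Choose the level small away from $p$. Let $y_\fm\in A(K_\fm)$ be the image under $f$ of the translate of the CM point by $\prod_{\fl\in\fm}{\rm diag}(\varpi_\fl,1)$. Its field of definition $K_\fm$ is abelian over $K$ and unramified at $p$. We include $K_\emptyset$ and $\nu$ among the data of \S\ref{ss:primes}. The group $\Gal(K_\fm/K_\emptyset)$ is a product of cyclic groups $\langle\sigma_\fl\rangle$ of order $N\fl+1$, and we normalize $\log_\fl\sigma_\fl=1$. The $\sigma_\fl$-conjugates of the CM point for $\fm\cup\fl$ make up the Hecke divisor of the point for $\fm$. So $y_{\fm\cup\fl}$ has trace $a_\fl y_\fm=0$, the eigenvalue vanishing because $\fl$ is inert. By the Eichler--Shimura relation, $y_{\fm\cup\fl}$ reduces to ${\rm Frob}_\fl y_\fm$ modulo $\fl$. The central character does not intervene, since it is trivial at $\fl$.

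Put $D_\fm=\prod_{\fl\in\fm}\sum_ii\sigma_\fl^i$. The residual representation of $V$ has no invariants over $K_\fm$, as it is a sum of characters ramified at $p$. So the Kummer class modulo $p^n$ of $\sum_{\sigma\in\Gal(K_\emptyset/K)}\nu(\sigma)\sigma D_\fm y_\fm$ descends uniquely to $K$. Let $\kappa_\fm$ be the limit of these classes. Write $\{\alpha,\alpha'\}=\{\xi_1,\xi_2^c\}$, in either order. The standard local computations (\cite[\S4]{McC}, \cite[\S1.7]{How}, \cite[\S5]{Nek1}) give:
\begin{itemize}
\item[(K1)] $\kappa_\fm\in\Sel_\fm(\alpha)\oplus\Sel_\fm(\alpha')$, and $\kappa_\emptyset$ is a nonzero multiple of $y$.
\item[(K2)] For $\fl\notin\fm$, the $\alpha$-component of $\loc_\fl\kappa_\fm$ is nonzero if and only if the $\alpha'$-component of $\loc_\fl\kappa_{\fm\cup\fl}$ is nonzero.
\end{itemize}
In (K1), the conditions at $P$ hold at finite level after multiplication by a fixed integer, because $K_\fm/K_\emptyset$ is unramified there. For (K2), the value of $\kappa_{\fm\cup\fl}$ at $\sigma_\fl$ is $\pm{\rm Frob}_\fl$ applied to the value of $\kappa_\fm$ at Frobenius, and ${\rm Frob}_\fl\in G_F\smallsetminus G_K$ exchanges the two summands of $V$. None of this requires $\prod Q_v\neq0$, and the same construction for $A^\vee$ gives classes $\kappa_\fm^\vee$.

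\begin{lem}\label{lem:core}
If $\kappa_\fm$ has a nonzero $\alpha$-component, then $\Sel_\fm(\alpha')=0$ and $\dim\Sel_\fm(\alpha)=1$.
\end{lem}

\begin{proof}
Suppose that $0\neq x\in\Sel_\fm(\alpha')$. By Lemma \ref{lem:cheb} there is an $\fl$ at which $x$ and the $\alpha$-component of $\kappa_\fm$ are nonzero. By (K2), $\Sel_{\fm\cup\fl}(\alpha')$ is also nonzero at $\fl$, which contradicts Lemma \ref{lem:pm}. So $\Sel_\fm(\alpha')=0$. Now choose $\fl$ with $\loc_\fl\kappa_\fm\ne0$. Applying the first part to $\kappa_{\fm\cup\fl}$ gives $\Sel_{\fm\cup\fl}(\alpha)=0$, and we conclude by Lemma \ref{lem:pm}.
\end{proof}

\begin{prop}\label{prop:structure}
Suppose that $\kappa_\fm\ne0$, with $\rho=|\fm|$ minimal. Then the larger of $\dim\Sel_\emptyset(\alpha)$ and $\dim\Sel_\emptyset(\alpha')$ is $\rho+1$.
\end{prop}

\begin{proof}
Say $\kappa_\fm$ lies in the $\alpha$-summand. Lemmas \ref{lem:pm} and \ref{lem:core} give $\dim\Sel_\emptyset(\alpha)\le\rho+1$ and $\dim\Sel_\emptyset(\alpha')\le\rho$. By (K2) and minimality, every $\kappa_\fn$ with $|\fn|=\rho$ is trivial at the primes of $\fn$. So it lies in the Bloch--Kato Selmer group.

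Let $\fl\in\fm$, and let $x$ span $\Sel_{\fm\smallsetminus\fl}(\alpha')$. Choose $\fl'$ at which $x$ and $\kappa_\fm$ are nonzero, and put $\fn=(\fm\smallsetminus\fl)\cup\fl'$. The class $\kappa_{\fm\cup\fl'}$ lies in the $\alpha'$-summand and is nonzero at $\fl'$. If it vanished at $\fl$, it would lie in $\Sel_\fn(\alpha')$, and together with $x$ it would contradict Lemma \ref{lem:pm}. By (K2), $\kappa_\fn\in\Sel_\emptyset(\alpha)$ is therefore nonzero at $\fl$. It is zero at the other primes of $\fm$. These $\rho$ classes and $\kappa_\fm$ are linearly independent.
\end{proof}

\section{Arithmetic applications}\label{sec:appl}

\subsection{On Kolyvagin's conjecture}
Let $\chi'$ be as in the introduction; it exists by (F2).

\begin{thm}\label{thm:kol}
For the pair $(\chi,\chi')$, some $\kappa_\fm$ is nonzero. The least size of such an $\fm$ is
\[
\max\{\dim\Sel_{\rm BK}(K,\chi),\ \dim\Sel_{\rm BK}(K,\chi')\}-1.
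\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:structure} it suffices to prove the first claim. By (F2), choose a quadratic twist $\tilde\chi$ of $\chi$, unramified at $p$, with $w(\tilde\chi)=w(\chi)$ and analytic rank at most one. We mark with a tilde the objects attached to the pair $(\tilde\chi,\chi')$. In each of the four Heegner systems, we call the summand $\chi'$ or $\chi'^c$ the \emph{common} summand.

By \eqref{eq:GZ}, $\tilde y$ and $\tilde y^\vee$ are nonzero. By (F3) they lie in the summands of root number $-1$. Apply Theorem \ref{thm:nonvan} to the rule that assigns to a set of primes the nonzero components of $\tilde\kappa_\fn$ and $\tilde\kappa_\fn^\vee$, for all its subsets $\fn$. We obtain a set $\fm$, of size $r$ say, such that $\Theta_\fm(\chi)$ has order $r$. By (K2) and induction, $\tilde\kappa_\fm$ and $\tilde\kappa_\fm^\vee$ are nonzero. Since $\Theta_\fm(\chi)\ne0$, (F1) gives $w(\chi)=(-1)^r$. Each prime of $\fm$ exchanges the two summands. So $\tilde\kappa_\fm$ and $\tilde\kappa_\fm^\vee$ lie in the common summands, whatever the parity of $r$.

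Choose a further Kolyvagin prime $\fl_0$ at which both classes are nonzero. The prime of $K$ above it splits completely in $K_\fm$ and $\tilde K_\fm$. For $\phi=\prod_{\fl\in\fm}(1+T_\fl)^{\ell_\fl}$, put
\[
y_\phi=\sum_{\sigma\in\Gal(K_\fm/K)}\nu\phi(\sigma)\,\sigma y_\fm.
\]
Project its Kummer class modulo $p^n$ to the common summand, evaluate at the Frobenius of $\fl_0$, and pass to the limit. This gives $Y\in\cO[[T_\fl:\fl\in\fm]]$. The traces of $y_\fm$ vanish, and
\[
\sum_i(1+T_\fl)^{hi}\sigma_\fl^i\equiv\sum_i\sigma_\fl^i+hT_\fl\sum_ii\sigma_\fl^i\pmod{T_\fl^2}.
\]
So $Y$ is divisible by $\prod T_\fl$, and the coefficient of $\prod T_\fl$ is $h^r$ times the common component of $\loc_{\fl_0}\kappa_\fm$. Define $Y^\vee$, $\tilde Y$ and $\tilde Y^\vee$ in the same way. The last two have order exactly $r$.

We claim that there are elementary factors $u$ and $\tilde u$ such that
\begin{equation}\label{eq:compare}
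\tilde u\cdot Y\,Y^\vee\,\Theta_\fm(\tilde\chi)=u\cdot\tilde Y\,\tilde Y^\vee\,\Theta_\fm(\chi).
\end{equation}
It suffices to check this at the torsion points where the nonzero series $\tilde Y\tilde Y^\vee\Theta_\fm(\chi)\prod((1+T_\fl)^h-1)$ does not vanish. Fix such a point and let $\phi=\phi_n$ be the corresponding characters. The following holds for almost all $n$.

The points $\tilde y_\phi$ and $\tilde y_\phi^\vee$ have nonzero common components. Apply Lemma \ref{lem:core}, with the empty set of primes, to the character $\tilde\nu\phi_n$ for this fixed $n$. It shows that these points span their respective Selmer groups. They therefore span dual eigenspaces of the Mordell--Weil groups, and $\langle\tilde y_\phi,\tilde y_\phi^\vee\rangle_{\rm NT}\neq0$. Moreover $L(\chi\phi,1)\ne0$, so by (F3) the points $y_\phi$ and $y_\phi^\vee$ lie in the common summands. Hence $y_\phi=a\tilde y_\phi$ and $y_\phi^\vee=a^\vee\tilde y_\phi^\vee$ for some scalars $a$ and $a^\vee$.

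By Faltings' theorem, the identification of the common summands is induced by a fixed element of $\Hom(A_{\overline K},\tilde A_{\overline K})\otimes\overline\Q_p$. Functoriality of heights then gives
\[
\langle y_\phi,y_\phi^\vee\rangle_{\rm NT}=C'aa^\vee\langle\tilde y_\phi,\tilde y_\phi^\vee\rangle_{\rm NT},
\]
where $C'\neq0$ is independent of $\phi$ and $n$. On the other hand $w(\chi'\phi^{-1})=-1$, so \eqref{eq:GZ} gives
\begin{align*}
\langle y_\phi,y_\phi^\vee\rangle_{\rm NT}&=Q\cdot u_1(\phi)\,L(\chi\phi,1)\,L'(\chi'\phi^{-1},1),\\
\langle\tilde y_\phi,\tilde y_\phi^\vee\rangle_{\rm NT}&=Q\cdot\tilde u_1(\phi)\,L(\tilde\chi\phi,1)\,L'(\chi'\phi^{-1},1).
\end{align*}
Here $Q$ collects the factors $(N\fl+1)^2$ and the toric integrals at $\fl\in\fm$. It is the same in both lines, because the local data at these primes are the same. The factors $u_1$ and $\tilde u_1$ collect the constants and the toric integrals at $P$, and they are elementary. Indeed, $\phi$ is trivial at a non-split prime of $P$. At a split prime, $Q_v$ is a product of two normalized zeta integrals, hence a Laurent polynomial in the value of $\phi$, and it is nonzero at $\phi=1$ by the choice of parametrizations.

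Dividing the two formulas, we obtain
\[
C'\tilde u_1(\phi)L(\tilde\chi\phi,1)\cdot y_\phi\otimes y_\phi^\vee=u_1(\phi)L(\chi\phi,1)\cdot\tilde y_\phi\otimes\tilde y_\phi^\vee.
\]
Multiply by the elementary factors of the two series $\Theta_\fm$ and by a fixed power of $p$. This gives an identity with integral coefficients in a tensor product of free cohomology modules. Localizing at $\fl_0$ modulo $p^n$ and passing to the limit proves \eqref{eq:compare}.

The right side of \eqref{eq:compare} has order $3r$. Each of $Y$, $Y^\vee$ and $\Theta_\fm(\tilde\chi)$ has order at least $r$. So $Y$ has order exactly $r$, and $\kappa_\fm\neq0$.
\end{proof}

\subsection{On the Bloch--Kato conjecture in ranks zero and one}

\begin{thm}\label{thm:main}
Assume {\rm(H1)} and {\rm(H2)}. Then $w(\chi)=(-1)^{\dim\Sel_{\rm BK}(K,\chi)}$. For $r\in\{0,1\}$, we have $\dim\Sel_{\rm BK}(K,\chi)=r$ if and only if $\ord_{s=1}L(\chi,s)=r$. When $r=1$, the Selmer group is spanned by a Heegner point.
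\end{thm}

\begin{proof}
Suppose first that $\chi$ has analytic rank $r\le1$. The Heegner point of $(\chi,\chi')$ is nonzero by \eqref{eq:GZ}, and it lies in the summand of root number $-1$ by (F3). Lemma \ref{lem:core} shows that $\Sel_{\rm BK}(K,\chi)$ has dimension $r$, and that it is spanned by this point if $r=1$.

Now let $\chi$ be arbitrary, and take $\fm$ as in the proof of Theorem \ref{thm:kol}. There we saw that $w(\chi)=(-1)^{|\fm|}$ and that $\kappa_\fm$ has a nonzero $\chi'^c$-component. By Lemma \ref{lem:core}, $\Sel_\fm(\chi)=0$. By Lemma \ref{lem:pm}, $\dim\Sel_{\rm BK}(K,\chi)\equiv|\fm|\pmod2$. This proves the parity statement.

Finally suppose that $\dim\Sel_{\rm BK}(K,\chi)=r\le1$. By parity, $\chi'$ has analytic rank $1-r$. It satisfies (H1) and (H2), so its Selmer group has dimension $1-r$ by the first paragraph. Theorem \ref{thm:kol} now gives $\kappa_\emptyset\ne0$. By \eqref{eq:GZ}, $L(\chi,s)L(\chi',s)$ has a simple zero at $s=1$. Hence $\ord_{s=1}L(\chi,s)=r$.
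\end{proof}

\subsection{On the Birch and Swinnerton-Dyer conjecture}

\begin{cor}\label{cor:ell}
Theorem \ref{thmB} holds.
\end{cor}

\begin{proof}
The Hecke character $\chi$ of $E$ over $K=FK_0$ is self-dual, takes values in $K_0$, and is unramified at $p$. Its type consists of the extensions of one embedding of $K_0$. Frobenius preserves this type if $p$ splits in $K_0$, and carries it to its complement if $p$ is inert. So (H1) and (H2) hold. We have $V_pE\otimes\overline\Q_p={\rm Ind}_K^F\chi$. Hence $L(E/F,s)=L(\chi,s)$, and the Selmer corank of $E/F$ is $\dim\Sel_{\rm BK}(K,\chi)$. Theorem \ref{thm:main} gives the analytic rank. If $r=1$, the Selmer group is spanned by a Heegner point, which comes from $E(K)\otimes\overline\Q_p$ by Faltings' theorem. As $\operatorname{rank}E(K)=2\operatorname{rank}E(F)$, the rank of $E(F)$ equals the corank in both cases. So $\Sha(E/F)[p^\infty]$ is finite.
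\end{proof}

\begin{cor}\label{cor:sha}
Let $\mathcal B$ be an abelian variety over a CM field $K$, with complex multiplication over $K$ by a CM field $\mathcal K$, whose Hecke character $\chi$ is self-dual. If $\dim_{\mathcal K}\mathcal B(K)\otimes\Q=r\le1$ and $\Sha(\mathcal B/K)$ is finite, then $\ord_{s=1}L(\chi,s)=r$.
\end{cor}

\begin{proof}
The hypotheses give $\dim\Sel_{\rm BK}(K,\chi)=r$ for every $p$. Apply Theorem \ref{thm:main} to a large prime that splits completely in $F$.
\end{proof}

\begin{thebibliography}{BHTY}
\bibitem[BKL]{BKL} A.~Beilinson, G.~Kings and A.~Levin, \emph{Topological polylogarithms and $p$-adic interpolation of $L$-values of totally real fields}, Math. Ann. 371 (2018).
\bibitem[BDP]{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{$p$-adic Rankin $L$-series and rational points on CM elliptic curves}, Pacific J. Math. 260 (2012).
\bibitem[BCST]{BCST} A.~Burungale, F.~Castella, C.~Skinner and Y.~Tian, \emph{$p^\infty$-Selmer groups and rational points on CM elliptic curves}, Ann. Math. Qu\'e. 46 (2022).
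\bibitem[BD]{BD} A.~Burungale and D.~Disegni, \emph{On the non-vanishing of $p$-adic heights on CM abelian varieties, and the arithmetic of Katz $p$-adic $L$-functions}, Ann. Inst. Fourier 70 (2020).
\bibitem[BHTY]{BHTY} A.~Burungale, W.~He, Y.~Tian and X.~Ye, \emph{Mod $\ell$ non-vanishing of self-dual Hecke $L$-values over CM fields and applications}, arXiv:2508.19706.
\bibitem[BKO]{BKO} A.~Burungale, S.~Kobayashi and K.~Ota, \emph{$p$-adic $L$-functions and rational points on CM elliptic curves at inert primes}, J. Inst. Math. Jussieu 23 (2024).
\bibitem[BT1]{BT1} A.~Burungale and Y.~Tian, \emph{$p$-converse to a theorem of Gross--Zagier, Kolyvagin and Rubin}, Invent. Math. 220 (2020).
\bibitem[BT2]{BT2} A.~Burungale and Y.~Tian, \emph{Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI}, arXiv:2612.09147.
\bibitem[B\"uy]{Buy} K.~B\"uy\"ukboduk, \emph{On the Iwasawa theory of CM fields for supersingular primes}, Trans. Amer. Math. Soc. 370 (2018).
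\bibitem[Col]{Col} P.~Colmez, \emph{R\'esidu en $s=1$ des fonctions z\^eta $p$-adiques}, Invent. Math. 91 (1988).
\bibitem[DS]{DS} S.~Dasgupta and M.~Spie\ss, \emph{Partial zeta values, Gross's tower of fields conjecture, and Gross--Stark units}, J. Eur. Math. Soc. 20 (2018).
\bibitem[Dis]{Dis} D.~Disegni, \emph{The $p$-adic Gross--Zagier formula on Shimura curves}, Compos. Math. 153 (2017).
\bibitem[Do]{Do} K.~T.~Do, \emph{Euler systems for self-dual Hecke characters over biquadratic fields with applications}, arXiv:2610.28196.
\bibitem[FW]{FW} Y.~Fan and X.~Wan, \emph{$p$-adic Waldspurger formula for non-split primes and converse of Gross--Zagier and Kolyvagin theorem}, arXiv:2304.09806.
\bibitem[FH]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on ${\rm GL}(2)$}, Ann. of Math. 142 (1995).
\bibitem[GGP]{GGP} W.~T.~Gan, B.~Gross and D.~Prasad, \emph{Restrictions of representations of classical groups: examples}, Ast\'erisque 346 (2012).
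\bibitem[Gr1]{Gr1} B.~Gross, \emph{On the values of abelian $L$-functions at $s=0$}, J. Fac. Sci. Univ. Tokyo 35 (1988).
\bibitem[Gr2]{Gr2} B.~Gross, \emph{Kolyvagin's work on modular elliptic curves}, in: $L$-functions and Arithmetic, Cambridge Univ. Press, 1991.
\bibitem[Haz]{Haz} M.~Hazewinkel, \emph{Formal Groups and Applications}, Academic Press, 1978.
\bibitem[How]{How} B.~Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. 140 (2004).
\bibitem[Hs]{Hs} M.-L.~Hsieh, \emph{Eisenstein congruence on unitary groups and Iwasawa main conjectures for CM fields}, J. Amer. Math. Soc. 27 (2014).
\bibitem[KS]{KS} G.~Kings and J.~Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann. of Math. 202 (2025).
\bibitem[Kol]{Kol} V.~Kolyvagin, \emph{On the structure of Selmer groups}, Math. Ann. 291 (1991).
\bibitem[KN]{KN} D.~Kriz and A.~Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.
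\bibitem[Kur]{Kur} M.~Kurihara, \emph{The structure of Selmer groups of elliptic curves and modular symbols}, in: Iwasawa Theory 2012, Springer, 2014.
\bibitem[McC]{McC} W.~McCallum, \emph{Kolyvagin's work on Shafarevich--Tate groups}, in: $L$-functions and Arithmetic, Cambridge Univ. Press, 1991.
\bibitem[Nek1]{Nek1} J.~Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, in: $L$-functions and Galois Representations, Cambridge Univ. Press, 2007.
\bibitem[Nek2]{Nek2} J.~Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).
\bibitem[OA]{OA} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint, 2026, github.com/openai/math.
\bibitem[Rub]{Rub} K.~Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. 103 (1991).
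\bibitem[Scz]{Scz} R.~Sczech, \emph{Eisenstein group cocycles for ${\rm GL}_n$ and values of $L$-functions}, Invent. Math. 113 (1993).
\bibitem[Swe]{Swe} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.
\bibitem[YZZ]{YZZ} X.~Yuan, S.-W.~Zhang and W.~Zhang, \emph{The Gross--Zagier Formula on Shimura Curves}, Ann. of Math. Stud. 184, Princeton Univ. Press, 2013.
\end{thebibliography}

\end{document}
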